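\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cAut}{\overline{\rm Aut}}
\newcommand{\Wh}{{\rm Wh}}
\newcommand{\Car}{{\rm Car}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bs}{\backslash}

\begin{document}
\title[Separability of automorphism orbits]{Separability of automorphism orbits in virtually special hyperbolic groups and its applications}
\author{Claude}
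\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a torsion-free virtually compact special hyperbolic group $G$, the $\Aut(G)$-orbit of every finite tuple of elements is closed in the profinite topology. A strong form of this property is shown to pass to free products of freely indecomposable groups. As applications, every element of a closed hyperbolic surface group is determined up to automorphism by the measures it induces on finite groups, and automorphism orbits are separable in right angled Artin groups whose graphs have no induced path on four vertices.
\end{abstract}

\keywords{Conjugacy separability, Whitehead problem, profinite completion, virtually special groups, free products, JSJ decomposition.}
\subjclass[2020]{20E26, 20E18, 20E36, 20F67, 20F36}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a finitely generated residually finite group, with profinite completion $\wh G$. A subset of $G$ is \textit{separable} if it is closed in the profinite topology, and $G$ is \textit{conjugacy separable} if every orbit of the group of inner automorphisms is separable. Minasyan \cite{Min12} proved that right angled Artin groups are hereditarily conjugacy separable. He deduced the same for torsion-free hyperbolic groups that are virtually compact special in the sense of Haglund and Wise \cite{HW}, and torsion was later allowed by Minasyan and Zalesskii \cite{MZ}. By Agol's theorem \cite{Agol}, these results cover the hyperbolic groups acting geometrically on ${\rm CAT}(0)$ cube complexes.

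This paper is about the orbits of the full automorphism group. Their separability is related to the Whitehead problem in the way that conjugacy separability is related to the conjugacy problem. The Whitehead problem is solvable in hyperbolic groups (Dahmani and Guirardel \cite{DG11}) and in right angled Artin groups (Day \cite{Day}). Separability results in the literature concern particular orbits. In free groups they cover, for instance, primitive elements (Puder and Parzanchevski \cite{PP}) and powers of primitive elements and of commutators of basis elements (Hanany, Meiri and Puder \cite{HMP}); see also \cite{JSZ}. In closed orientable surface groups, Wang and Xu \cite{WX} have recently treated powers of simple closed curves.

For inductive arguments one needs a property involving several tuples at once. The group $\Aut(\wh G)$ is profinite, and we write $\cAut(G)$ for the closure of $\Aut(G)$ in it.

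\begin{df}\label{df:AS}
The group $G$ is \textit{automorphism separable} if the following holds. Let $\alpha\in\cAut(G)$, and let $\iota_j,\iota_j':H_j\to G$, $j=1,\dots,n$, be homomorphisms from finitely generated groups such that each $\alpha\circ\iota_j$ is conjugate to $\iota'_j$ in $\wh G$. Then there is $\varphi\in\Aut(G)$ such that each $\varphi\circ\iota_j$ is conjugate to $\iota'_j$ in $G$.
\end{df}

Since $\cAut(G)$ is compact, in such a group every $\Aut(G)$-orbit in $G^n$ is separable. Taking $\alpha={\rm id}$, $n=2$ and $\iota_1=\iota_2=\iota_1'$, one sees that $G$ is also conjugacy separable. Our main result is the following.

\begin{thm}\label{thm:main}
Torsion-free virtually compact special hyperbolic groups are automorphism separable.
\end{thm}

Remeslennikov \cite{Rem} and Stebe \cite{Stebe} showed that conjugacy separability passes to free products. The larger part of the proof of Theorem \ref{thm:main} is an analogue of their result, in which the factors need not be hyperbolic or torsion-free.

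\begin{thm}\label{thm:free_prod}
The free product of finitely many freely indecomposable automorphism separable groups is automorphism separable.
\end{thm}

In general, $\cAut(G)$ cannot be replaced by $\Aut(\wh G)$ in Definition \ref{df:AS}.

\begin{ex}
Let $G=F(a,b)\times\langle t\rangle$. Choose a unit $\lambda\in\wh\Z$ congruent to $2$ modulo $5$ and write $2=\lambda+5\mu$. The automorphism $a\mapsto at^\mu$, $b\mapsto b$, $t\mapsto t^\lambda$ of $\wh G$ sends $a^5t$ to $a^5t^2$. No automorphism of $G$ does so, because the exponent of $t$ in any image of $a^5t$ is $\pm1$ modulo $5$.
\end{ex}

The idea of the proof is to locate the parts of $G$ on which $\alpha$ is forced to be discrete, and to change $\alpha$ on the remaining parts, which turn out to be surfaces and Dehn twists. Section \ref{sec:frames} sets up the language for this. In Section \ref{sec:surf} discreteness on surfaces is detected by intersection numbers, as in \cite{Boggi,WX}. Sections \ref{sec:cuts}--\ref{sec:plain} deal with free products of finite and free groups. There discreteness is detected by the cut sets of Cashen and Macura \cite{CM}, which we show to be visible in the profinite completion. In Section \ref{sec:free_prod} we approximate an arbitrary free product by free products with finite factors, in the spirit of \cite{DG18}. One-ended groups are treated in Section \ref{sec:main}.

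\section{Consequences of the main theorem}
In terms of finite quotients, Theorem \ref{thm:main} gives the following.

\begin{cor}
Let $G$ be a torsion-free hyperbolic group acting geometrically on a ${\rm CAT}(0)$ cube complex, and let $g,g'\in G$ lie in different $\Aut(G)$-orbits. Then $G$ has a characteristic subgroup $N$ of finite index such that no automorphism of $G$ maps $gN$ to $g'N$. The same holds for finite tuples of elements and of conjugacy classes.
\end{cor}

Examples include torsion-free finitely presented $C'(1/6)$ groups \cite{Wise} and torsion-free finite index subgroups of hyperbolic Coxeter groups (see \cite[Section 2]{Min12}).

An element $g\in G$ induces a probability measure on each finite group $Q$, namely the law of its image under a uniformly random homomorphism $G\to Q$. Two elements induce the same measures if and only if they lie in the same $\Aut(\wh G)$-orbit \cite[Theorem 2.2]{HMP}. For surface groups our argument applies to every automorphism of the completion. This extends the theorem of Wang and Xu \cite{WX} from simple closed curves to all curves.

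\begin{thm}\label{thm:surface}
Let $G$ be the fundamental group of a closed hyperbolic surface, orientable or not. Two elements of $G$ that induce the same measure on every finite group lie in the same $\Aut(G)$-orbit.
\end{thm}

In Section \ref{sec:RAAG} we apply Theorem \ref{thm:free_prod} to right angled Artin groups.

\begin{thm}\label{thm:RAAG}
If a finite graph has no induced path on four vertices, then the associated right angled Artin group is automorphism separable.
\end{thm}

We do not know whether Theorem \ref{thm:RAAG} holds for all graphs, or whether Theorem \ref{thm:main} holds for all virtually compact special hyperbolic groups with torsion.

\section{Lines and frames}\label{sec:frames}
A group is \textit{plain} if it is the free product of finitely many finite groups and a finitely generated free group. In this section each of $V$ and $V'$ is either plain, or torsion-free, hyperbolic and virtually compact special. \textit{Elementary} means virtually cyclic. A \textit{line} of $V$ is a maximal infinite elementary subgroup; it is isomorphic to $\Z$ or $D_\infty$. A \textit{profinite line} is a conjugate in $\wh V$ of the closure of a line. We identify a line with its closure when this causes no confusion. The following facts are known.

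\begin{itemize}
\item[(P1)] Products of finitely many quasiconvex subgroups of $V$ are separable \cite{HW,Min06}. In particular, the closure of a quasiconvex subgroup is its profinite completion. Finitely generated subgroups of plain groups are plain and quasiconvex.
\item[(P2)] If $E,E'$ are lines, $x\in\wh V$ and $\ol E\cap x\ol{E'}x^{-1}$ is infinite, then $x\in\ol Eg$ for some $g\in V$ with $gE'g^{-1}=E$. This is the malnormality of closures from \cite[Section 3]{WZ}, applied to a torsion-free normal subgroup of finite index.
\item[(P3)] If $V$ is plain, then every finite subgroup of $\wh V$ is conjugate into a finite factor, and the centralizer in $\wh V$ of a non-trivial element of a factor lies in that factor \cite{HR}.
\end{itemize}

A \textit{frame} is a coset $xV\subseteq\wh V$. Let $\cB(V)$ be the bipartite graph whose vertices are the frames and the profinite lines, in which $xV$ is joined to $x\ol Ex^{-1}$ for every line $E$. The group $\wh V$ acts on $\cB(V)$, and the stabilizer of $xV$ is $xVx^{-1}$.

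\begin{lemma}\label{lem:forest}
The graph $\cB(V)$ is a forest.
\end{lemma}

\begin{proof}
Suppose that $x_1V,\ell_1,\dots,x_nV,\ell_n$ is a cycle. Write $\ell_i=x_i\ol{E_i}x_i^{-1}$ and pick $a_i\in E_i$ of infinite order. By (P2), $x_{i+1}=x_ia_i^{\lambda_i}g_i$ with $\lambda_i\in\wh\Z$ and $g_i\in V$, indices being taken modulo $n$. The vertices of the cycle are distinct, so $\lambda_i\notin\Z$ and $g_iE_{i+1}g_i^{-1}\ne E_i$.

Given $R$, choose $m$ so that no $\lambda_i$ is congruent modulo $m$ to an integer in $[-R,R]$. The set of products $a_1^{k_1}g_1\cdots a_n^{k_n}g_n$ with $k_i\equiv\lambda_i \pmod m$ is separable by (P1). Its closure contains $1$, so the set itself contains $1$. But for large $R$ such products are represented by long quasigeodesics and are non-trivial (see \cite[Section 2]{Ols}).
\end{proof}

Let $\alpha:\wh V\to\wh{V'}$ be an isomorphism. A subgroup $H\le V$ is an \textit{anchor} of $\alpha$ if $\alpha(H)$ is conjugate into $V'$, that is, if $\alpha(H)$ fixes a frame. A homomorphism $\varphi:V\to V'$ \textit{agrees with $\alpha$ on $H$} if the restrictions of $\varphi$ and $\alpha$ to $H$ are conjugate in $\wh{V'}$. To \textit{normalize} $\alpha$ is to compose it with an inner automorphism.

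\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] Let $H\le V$ be non-elementary, or finite and non-trivial. If $x\in \wh V$ and $xHx^{-1}\le V$, then $x\in V$.
\item[(b)] If $V$ is plain, then two homomorphisms from a finitely generated group to $V$ that are conjugate in $\wh V$ are conjugate in $V$.
\item[(c)] If a line $E$ contains an infinite anchor, then $\alpha$ can be normalized so that $\alpha(E)$ is a line of $V'$.
\item[(d)] A non-elementary subgroup that contains an anchor of finite index is an anchor.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A non-elementary $H$ has infinite intersection with two distinct lines. By (P2), their conjugates by $x$ are lines of $V$. Hence $V$ and $xV$ have two common neighbours in $\cB(V)$, and so they coincide. If $H$ is finite, we may assume that $H$ and $xHx^{-1}$ lie in finite factors. The retraction onto the factor containing $H$ shows that it is the same factor, and that some element $q$ of it conjugates $H$ in the same way as $x$. Now apply (P3) to $q^{-1}x$.

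(b) By (a), we may assume that the images are infinite and elementary. By (P2), we may assume that they lie in one line and that the conjugator is $t^\mu$, where $t$ is a translation in this line and $\mu\in\wh\Z$. If the images are cyclic, the homomorphisms are equal. Otherwise $t^{2\mu}r\in V$ for a reflection $r$, so $2\mu\in\Z$ and $\mu\in\Z$.

(c) Applying (P2) in both groups, we can normalize $\alpha$ so that $\alpha(\ol E)=\ol{E'}$ for a line $E'$. If $t,t'$ generate the translation subgroups, then $\alpha(t)=(t')^\lambda$ for a unit $\lambda$ that has a non-zero multiple in $\Z$. Thus $\lambda=\pm1$. A reflection of $E$ is mapped to $(t')^\mu r'$ for a reflection $r'\in E'$, and conjugation by a profinite power of $t'$ makes $\mu$ equal to $0$ or $1$.

(d) We may assume that the anchor is normal, and then (a) applies.
\end{proof}

A \textit{line tree} for $V$ is a bipartite $V$-tree $\cT$ with finitely many orbits of edges and infinite edge stabilizers, whose vertices are of two types. The \textit{line vertices} are distinct lines of $V$, on which $V$ acts by conjugation; they have finite valence. The \textit{big vertices} have non-elementary stabilizers, which are quasiconvex.

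Put $\wh\cT=\varprojlim U\bs\cT$, where $U$ runs over the finite index normal subgroups. By (P1), this is a profinite tree that contains $\cT$, and the stabilizers in $\wh V$ are the conjugates of the closures of the stabilizers in $V$. We use the following standard facts; see \cite[Chapters 2, 4, 6 and 8]{Ribes}.
\begin{itemize}
\item[(T1)] The sequence $0\to\Ft[[{\rm edges}]]\to\Ft[[{\rm vertices}]]\to\Ft\to0$ is exact. The classes of vertices joined by finite edge paths, called \textit{abstract components}, span ordinary trees.
\item[(T2)] Any two vertices lie in a smallest closed connected subgraph, which is fixed pointwise by every element fixing both.
\item[(T3)] If $h\in V$ is hyperbolic on $\cT$, then $\ol{\langle h\rangle}$ acts freely on $\wh\cT$, and the closure of the axis of $h$ is its unique minimal invariant subtree.
\end{itemize}

We say that $\alpha$ \textit{matches} line trees $\cT$ and $\cT'$ if there is an $\alpha$-equivariant type-preserving isomorphism $\wh\cT\to\wh{\cT'}$, also denoted by $\alpha$. For a vertex $v\in\cT$ we can then normalize $\alpha$ so that $v'=\alpha(v)\in\cT'$. This gives an isomorphism $\alpha_v:\wh{V_v}\to\wh{V'_{v'}}$, well defined up to conjugation.

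\begin{lemma}\label{lem:elliptic}
Suppose that $\alpha$ matches $\cT$ and $\cT'$, and that a finitely generated anchor $H$ of $\alpha$ fixes $v\in\cT$. Then $H$ fixes a line vertex of $\cT$, or $H$ is an anchor of $\alpha_v$.
\end{lemma}

\begin{proof}
By (P3), we may assume that $H$ is infinite. Normalize $\alpha$ so that $\alpha(H)\le V'$. By (T3), no element of $\alpha(H)$ is hyperbolic, so $\alpha(H)$ fixes a vertex $u\in\cT'$. If $u=\alpha(v)$, then $H$ is an anchor of $\alpha_v$. Otherwise $H$ fixes an edge of $\wh\cT$ by (T2). The line vertex of this edge belongs to $\cT$ by (P2).
\end{proof}

\begin{lemma}\label{lem:assembly}
Suppose that $\alpha$ matches line trees with plain vertex groups and that every line vertex is an anchor. Suppose that for every big vertex $v$ there is an isomorphism $\varphi_v:V_v\to V'_{v'}$ agreeing with $\alpha_v$ on the incident edge groups. Then there is an isomorphism $\varphi:V\to V'$ that agrees with $\alpha$ on the line vertices and restricts to a conjugate of $\varphi_v$ for each $v$ in a set of orbit representatives.
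\end{lemma}

\begin{proof}
The matching gives an isomorphism of the finite quotient graphs. Let $e$ be an edge joining a line vertex $c$ to a big vertex $v$. By Lemma \ref{lem:basic}(c), we can normalize $\alpha$ so that it restricts to an isomorphism $V_c\to V'_{c'}$. All edges of $\wh{\cT'}$ at $c'$ belong to $\cT'$, so $\alpha$ also restricts to an isomorphism $V_e\to V'_{e'}$, where $e'=\alpha(e)$. By Lemma \ref{lem:basic}(b), this is conjugate in $V'_{v'}$ to the restriction of $\varphi_v$. We have obtained an isomorphism of graphs of groups.
\end{proof}

\section{Surfaces}\label{sec:surf}
Let $O$ and $O'$ be the groups of compact hyperbolic $2$-orbifolds with geodesic boundary. We assume that either both are plain and have non-empty boundary, or $O=O'$ is a closed surface group. Lines are identified with their axes in the hyperbolic plane. Let $\alpha:\wh O\to\wh{O'}$ be an isomorphism that maps the set of profinite boundary lines onto the set of profinite boundary lines.

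Here and below, a \textit{small} subgroup is a sufficiently small open normal subgroup. For small $U\le\wh O$, both $U$ and $\alpha(U)$ correspond to orientable surfaces of positive genus. The map $\alpha$ induces an isomorphism between the completions of the closed surface groups obtained by capping off their boundaries. Surface groups are good in Serre's sense, so $\alpha$ preserves the intersection form on $H_1(U;\wh\Z)$ up to a unit.

\begin{lemma}\label{lem:orient}
If the boundary is non-empty, then $\alpha$ preserves the orientation character. Moreover, there is a unit $\lambda\in\wh\Z$ such that $\alpha$ sends each primitive boundary translation to a conjugate of the $(\pm\lambda)$-th power of a primitive boundary translation.
\end{lemma}

\begin{proof}
The relations in $H_1(U;\wh\Z)$ among the oriented boundary loops $\partial_i$ are the multiples of $\sum\partial_i=0$. The group $\wh O$ acts on this rank one module by the orientation character. The map $\alpha$ sends $\partial_i$ to $\mu_i\partial_i'$ for some units $\mu_i$, and it preserves the relations. So all the $\mu_i$ are equal.
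\end{proof}

\begin{prop}\label{prop:surf}
Suppose that the boundary lines of $O$ are anchors. Then there is an isomorphism $\varphi:O\to O'$ that agrees with $\alpha$ on every anchor. Moreover, two non-elementary anchors that contain the same boundary line generate an anchor.
\end{prop}

\begin{proof}
We may assume that the set $\mathcal A$ of lines that are anchors is non-empty.

\smallskip\noindent
\underline{\textit{Step 1:}} \textit{if $a,b\in\mathcal A$ cross, then $\alpha(a)$ and $\alpha(b)$ are adjacent to a common frame $X(a,b)$, in which they cross.}

Work in orientable torsion-free subgroups of finite index. The elements $g$ such that $gb$ crosses $a$ form finitely many double cosets of the translation groups of $a$ and $b$. By (P1), a small $U$ meets only the trivial one among them. Hence all intersection points of the loops defined by $a$ and $b$ in the corresponding cover have the same sign, and their intersection number is non-zero.

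Write $\alpha(a)=xa'x^{-1}$ and $\alpha(b)=yb'y^{-1}$ with lines $a',b'$. The union of the double cosets $\ol{a'}g\ol{b'}$ for which $gb'$ crosses $a'$ is closed. If it did not contain $x^{-1}y$, the loops defined by $\alpha(a)$ and $\alpha(b)$ would have intersection number zero for small $U$. So it contains $x^{-1}y$, which is the claim. The frame is unique by Lemma \ref{lem:forest}.

\smallskip\noindent
\underline{\textit{Step 2:}} \textit{the regions filled by anchors.}

Suppose that $a$ crosses both $b$ and $c$, all three in $\mathcal A$. Let $t,s$ be translations in $a,b$. Their images fix $X(a,b)$, so $\langle t,s\rangle$ is an anchor. For large $n$, the axis $a_1$ of $t^nst^n$ differs from $a$ and crosses $c$. We obtain a closed walk
$$X(a,b),\ \alpha(a),\ X(a,c),\ \alpha(c),\ X(c,a_1),\ \alpha(a_1),\ X(a,b)$$
in the forest $\cB(O')$. Its three lines are distinct, so its three frames coincide. Thus the frame is constant on each component $C$ of the crossing graph of $\mathcal A$ with at least two lines, and the stabilizer of $C$ is an anchor.

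The convex hull of $C$ covers the suborbifold filled by $C$. Its frontier lines are anchors by Lemma \ref{lem:basic}(c), and no member of $\mathcal A$ crosses them. Let $\cC$ be the set of members of $\mathcal A$ that are crossed by no member of $\mathcal A$. It is a disjoint family with finitely many orbits, and it contains the boundary lines. Call a complementary region of $\cC$ \textit{full} if it is the interior of one of the hulls above, and \textit{empty} otherwise.

A non-elementary anchor $H$ contains two crossing axes. Any two $H$-translates of one of them either cross or are crossed by a common axis of $H$. So $H$ stabilizes a full region. This proves the last assertion of the proposition, since a boundary line bounds only one region.

Let $q\in O$ be a reflection. Then $O$ is plain, so $q$ has finite centralizer, and its mirror is an arc joining two boundary lines $b_1,b_2$ that contain $q$. By Lemma \ref{lem:basic}(a), $\alpha(q)$ fixes only one frame. Hence $\langle b_1,b_2\rangle$ is an anchor, and the mirror lies in the closure of a full region. Thus the stabilizers of empty regions contain no reflections.

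\smallskip\noindent
\underline{\textit{Step 3:}} \textit{matching the dual trees.}

Define $\cC'$ in the same way using $\alpha^{-1}$. By Step 1, $\alpha$ maps the profinite lines conjugate to members of $\cC$ onto those conjugate to members of $\cC'$. Let $\cT$ and $\cT'$ be the line trees formed by these families and their regions. To recognize the regions we count in double covers, an idea used by Mochizuki \cite{Moc}.

Consider a finite orientable surface cover, and let $k$ be the number of interior loops coming from $\cC$. The number $n$ of regions equals $1+k-d$, where $d$ is the dimension of the span of these loops in the mod $2$ homology of the capped surface. So $\alpha$ preserves $n$.

Take a small $U$, so that all regions in its cover have positive genus. Consider the classes $\xi\in H^1(U;\Ft)$ that vanish on all loops coming from $\cC$, modulo those that vanish on all regions. This space is the direct sum of the first cohomology groups of the capped regions. If $\xi$ is non-zero on exactly $m$ regions, then the associated double cover has $2n-m$ regions. Hence $\alpha$ preserves $m$, and therefore it maps summands to summands, equivariantly.

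Thus, for a region $R$ with stabilizer $O_R$, the group $\alpha(\ol{O_R})$ fixes a region vertex in $\alpha(U)\bs\wh{\cT'}$ for all small $U$. By compactness it fixes one in $\wh{\cT'}$. The same holds for $\alpha^{-1}$, and by (T2) the stabilizer of a region fixes no other vertex. So $\alpha$ induces a bijection on region vertices. By (T2) and (P2), a region and a line are adjacent exactly when their stabilizers have infinite intersection. Hence $\alpha$ matches $\cT$ and $\cT'$.

\smallskip\noindent
\underline{\textit{Step 4:}} \textit{the vertex groups.}

Let $R$ be full and normalize $\alpha$ so that $\alpha(O_R)\le O'$. This subgroup is an anchor of $\alpha^{-1}$, so it lies in $O'_{R'}$ for a full region $R'$. By Lemma \ref{lem:basic}(a), $\alpha^{-1}(O'_{R'})\le O$. It is an anchor containing $O_R$, so it equals $O_R$. Thus $\alpha$ restricts to an isomorphism $O_R\to O'_{R'}$. If $\cC$ is empty, we are done.

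By symmetry, an empty region $R$ corresponds to an empty region $R'$. The two quotient orbifolds have non-empty boundary and no mirrors. They have the same number of boundary circles, the same orientability (Lemma \ref{lem:orient}), the same cone orders $n_j$ (by (P3)) and the same first Betti number. Up to conjugation, $\alpha_R$ sends the boundary generators $\partial_i$ to $(\partial'_i)^{\epsilon_i}$ with $\epsilon_i=\pm1$, and the rotation generators $r_j$ to $(r_j')^{m_j}$.

In the orientable case, orient all these generators positively. The relations among them in homology are generated by $n_jr_j=0$ and $\sum\partial_i+\sum r_j=0$. Hence all $\epsilon_i$ equal some $\epsilon$, and $m_j\equiv\epsilon\pmod{n_j}$. In the non-orientable case, the orientation cover gives $m_j\equiv\pm1\pmod{n_j}$. In both cases the classification of surfaces yields a homeomorphism inducing an isomorphism $\varphi_R$ that agrees with $\alpha_R$ on all the $\partial_i$ and $r_j$.

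Lemma \ref{lem:assembly} now gives $\varphi$. Every anchor stabilizes a full region or a member of $\cC$, or is a finite subgroup stabilizing an empty region. So $\varphi$ agrees with $\alpha$ on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
If $g,g'$ induce the same measures, then $\alpha(g)=g'$ for some $\alpha\in\Aut(\wh G)$. Proposition \ref{prop:surf} gives $\varphi\in\Aut(G)$ such that $\varphi(g)$ is conjugate to $g'$ in $\wh G$. These elements are conjugate in $G$, since $G$ is conjugacy separable.
\end{proof}

\section{Cuts and Whitehead graphs}\label{sec:cuts}
Let $P=P_1*\dots*P_k*F_r$, where the \textit{factors} $P_i$ are arbitrary non-trivial groups and $F_r$ is free of rank $r$. A \textit{Grushko tree} is a $P$-tree $T$ with finitely many orbits of edges and trivial edge stabilizers, whose non-trivial vertex stabilizers are the conjugates of the factors. A \textit{pattern} $L$ is a finite union of orbits of axes of hyperbolic elements. We identify an axis with its stabilizer, so that $L$ does not depend on $T$.

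For an edge $e$, let $L_e$ be the finite set of members of $L$ passing through $e$. We regard finite subsets of $L$ as elements of $\Ft[L]$. A \textit{cut} is a sum of sets $L_e$. This does not depend on $T$: under an equivariant map between Grushko trees, the midpoint of an edge has finite preimage, and an axis crosses the edge exactly when it crosses the preimage an odd number of times.

A \textit{minimal cut} is a non-empty cut containing no smaller non-empty cut. The \textit{classes} of $L$ are the classes of the equivalence relation generated by lying in a common minimal cut. We call $L$ \textit{connected} if it has exactly one class.

The \textit{Whitehead graph} $\Wh(v)$ has as vertices the edges of $T$ at $v$, and it has one edge for each member of $L$ passing through $v$. For a finite set $D$ of its vertices put $\delta D=\sum_{d\in D}L_d$. A \textit{defect} at $v$ is a pair $(e,D)$, where $D$ is a finite component of $\Wh(v)-e$ and $\emptyset\ne\delta D\ne L_e$. The tree is \textit{taut} if it has no defects. The next lemma is a form of Whitehead's cut vertex lemma, proved by unfolding as in \cite{Wil}.

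\begin{lemma}\label{lem:taut}
\begin{itemize}
\item[(a)] If $(e,D)$ is a defect at $v$ with $|D|$ minimal, then the sets $gD$, $g\in P_v$, are pairwise disjoint and do not contain $e$.
\item[(b)] Taut trees exist.
\item[(c)] In a taut tree every non-empty $L_e$ is a minimal cut.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $ge\in D$. At least two components of $\Wh(v)-ge$ are adjacent to $ge$, and one of them avoids $e$. That component lies in $D-ge$ and gives a smaller defect, which is impossible. So no translate of $D$ contains $e$. If $gD$ meets $D$, it follows that $gD=D$. Then $ge=e$, and so $g=1$.

(b) Given a defect as in (a), detach the edges in $D$ from $v$ and attach them to a new vertex. Join the new vertex by a new edge to the far end of $e$. By (a), this can be done equivariantly. The result is a Grushko tree in which $L_e$ has been split into two non-empty sets. The sum of the numbers $|L_e|$ over the orbits of edges is unchanged, and the number of non-zero terms has increased. So the process terminates.

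(c) Let $S=\sum_{d\in E}L_d$ be contained in $L_e$, where $E$ is a finite set of edges. Suppose that $E\not\subseteq\{e\}$. Take an edge of $E-e$ farthest from $e$, and let $u$ be its end nearer to $e$. Let $e'$ be the edge at $u$ that equals $e$ or leads towards $e$, and let $D$ be the set of other edges of $E$ at $u$. An axis through $u$ that avoids $e'$ is not in $S$, so it crosses $D$ an even number of times. Hence $D$ is a union of finite components of $\Wh(u)-e'$, and $\delta D$ is $\emptyset$ or $L_{e'}$. We may therefore remove $D$ from $E$, adding $e'$ modulo $2$ if necessary. Repeating this gives $S\in\{\emptyset,L_e\}$.
\end{proof}

Thus, in a taut tree, the classes are generated by the relation of sharing an edge. For a class $C$, let $T_C$ be the union of its axes and let $K_C$ be its stabilizer. The subtrees $T_C$ have no edges in common, and $K_C$ has finitely many orbits of edges in $T_C$. The Whitehead graphs of $C$ in $T_C$ are connected. So the vertex stabilizers in $K_C$ are finitely generated, and $C$ is a connected pattern for $K_C$.

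Let $\Theta$ be the bipartite $P$-tree in which each vertex of $T$ is joined to the subtrees $T_C$, and to the edges $e$ with $L_e=\emptyset$, that contain it.

\begin{lemma}\label{lem:conn}
If $L$ is connected, then $P$ has no non-trivial free splitting in which the factors and the members of $L$ are elliptic. If there are no factors and $L\neq\emptyset$, the converse holds.
\end{lemma}

\begin{proof}
Refine such a splitting to a Grushko tree. Each $L_e$ lies over one vertex of the splitting. Hence so does each minimal cut, and so does each class. If there is only one class, $P$ fixes this vertex. Conversely, if there are no factors and several classes, then $\Theta$ is a non-trivial splitting of this kind.
\end{proof}

\section{Null sets}\label{sec:null}
Let $V$ be plain, with its finite factors, and let $L$ be a pattern. Grushko trees are now locally finite, and passing to a torsion-free subgroup $F$ of finite index does not change the cuts. They are the sets $\delta f$ of members of $L$ whose two endpoints are separated by a locally constant function $f:\partial F\to\Ft$. Let $\wh L$ be the compact space of profinite lines conjugate to members of $L$.

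A \textit{cycle} is a function $z:L\to\Ft$ that is invariant under a subgroup of finite index and has sum zero over every cut. It extends continuously to $\wh L$. A finite set $A\subseteq\wh L$ is \textit{null} if $z(A):=\sum_{\ell\in A}z(\ell)$ vanishes for every cycle $z$. Minimal null sets are understood to be non-empty.

If $U$ is torsion-free and of finite index, a $U$-invariant function $z$ is a cycle exactly when
$$\sum_{\ell\in U\bs L}z(\ell)\,[U\cap\ell]=0\quad\text{in }H_1(U;\Ft),$$
where $[U\cap\ell]$ is the class of a generator. Hence \textit{an isomorphism $\alpha:\wh V\to\wh{V'}$ with $\alpha(\wh L)=\wh{L'}$ preserves cycles and null sets.}

Let $\cM$ be the quotient of $\Ft[L]$ by the cuts. For a vertex $v$ of a Grushko tree $T$, let $\cM_v\le\cM$ be the span of the lines through $v$. Cycles are linear forms on $\cM$.

\begin{lemma}\label{lem:ext}
Let $U\le V$ be torsion-free and of finite index. Suppose that subspaces $W_v\le\cM_v$ and linear forms $\zeta_v$ on $W_v$ are given $U$-equivariantly. Suppose that for adjacent $u,v$ we have $W_u\cap\cM_v=W_v\cap\cM_u$, and $\zeta_u=\zeta_v$ on this space. Then there is a cycle extending all the $\zeta_v$. Its restriction to one space $\cM_{v_0}$ can be any prescribed extension of $\zeta_{v_0}$.
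\end{lemma}

\begin{proof}
Let $\Omega_v$ be the set of extensions of $\zeta_v$ to $\cM_v$. For an edge $e=(u,v)$, let $\Omega_e$ be the set of forms on $\cM_u\cap\cM_v$ that agree with $\zeta_v$ on $W_v\cap\cM_u$. The restriction maps $\Omega_u\to\Omega_e$ and $\Omega_v\to\Omega_e$ are surjective and affine, so each has fibres of constant size.

Over each vertex of $U\bs T$ place $n$ points, where $n$ is a common multiple of the numbers $|\Omega_v|$, and label them evenly by $\Omega_v$. Over each edge choose a bijection that matches labels with equal restrictions. This defines a finite cover of $U\bs T$. Lift the map $T\to U\bs T$ to it, sending $v_0$ to a point with the prescribed label. We obtain forms $f_v\in\Omega_v$ that agree across edges and are invariant under a subgroup of finite index. Set $z(\ell)=f_v(\ell)$ for any vertex $v$ on $\ell$.
\end{proof}

A pattern in a free group $F$ of rank at least $2$ is a \textit{surface pattern} if it consists of the boundary subgroups of a compact surface with fundamental group $F$. Every cut of a surface pattern has even size.

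\begin{lemma}\label{lem:classes}
In a taut tree, every non-empty $L_e$ is a minimal null set. If $\alpha(\wh L)=\wh{L'}$ and $C$ is a class of $L$, then $\alpha$ can be normalized so that $\alpha(\ol C)=\ol{C'}$ and $\alpha(\ol{K_C})=\ol{K_{C'}}$ for a class $C'$ of $L'$. In particular, $L$ is connected if and only if $L'$ is. For free groups, $L$ is a surface pattern if and only if $L'$ is.
\end{lemma}

\begin{proof}
A proper non-empty subset of $L_e$ is non-zero in $\cM_v$, where $v$ is an end of $e$. So it is not null, by Lemma \ref{lem:ext} with all $W_u=0$.

The translates of the closures of the classes partition $\wh L$, and $\ol{K_C}$ is the stabilizer of $\ol C$. The restriction of a $U$-invariant cycle to a $U$-orbit of classes, extended by zero, is a cycle. Small subgroups $U$ separate the parts of the partition, so every minimal null set lies in one part. Thus $\alpha(C)$ lies in one part. The same applies to $\alpha^{-1}$, which gives the second assertion.

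If $L'$ is a surface pattern, its cycles are the constant functions. So the minimal null sets are the sets of two elements. Then $L$ is connected, and in its subtree $T_L$ of a taut tree every edge lies on exactly two lines. The Whitehead graphs are therefore circles. Attaching an annulus to $F\bs T_L$ along each orbit of lines gives the required surface.
\end{proof}

For the rest of this section $F$ is free of rank at least $2$. The \textit{decomposition space} of $L$ is obtained from $\partial F$ by identifying the two endpoints of each member of $L$. The pattern is \textit{rigid} if this space is connected and stays connected after removing any one or two points. In that case there are no cuts of size one or two, and $F$ has no splitting over a trivial or cyclic subgroup relative to $L$ (see \cite[Section 1]{Cas}).

\begin{lemma}\label{lem:fixed}
Let $L$ be rigid. If $d\in\cM$ is non-zero and is fixed by some $g\ne1$, then the axis of $g$ belongs to $L$ and represents $d$.
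\end{lemma}

\begin{proof}
Represent $d$ by a finite set $S$, so that $S+gS=\delta f_0$ for some $f_0$. Put $f=f_0+gf_0$ and $h=g^2$. Then $\delta f=S+hS$, and $f$ vanishes near the fixed points $g^{\pm\infty}$. The sum $u=\sum_{n\in\Z}h^nf$ is locally finite on $\partial F-\{g^{\pm\infty}\}$. By telescoping, it takes equal values at the two ends of every member of $L$ other than the axis of $g$. By rigidity, $u$ is constant.

Therefore $u^+=\sum_{n\ge0}h^nf$ is constant near $g^{+\infty}$ and near $g^{-\infty}$, so it extends to a locally constant function on $\partial F$. The cut $\delta u^+$ agrees with $S$, except possibly at the axis of $g$.
\end{proof}

The next lemma controls intersections in finite quotients. It plays the role that commuting retractions play in \cite{Min12}.

\begin{lemma}\label{lem:exact}
Let $X_j=A_jK_j\subseteq\wh F$, $j=1,\dots,n$, where each $K_j$ is finite, each $A_j$ is trivial or a profinite line, and the non-trivial $A_j$ are distinct.
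\begin{itemize}
\item[(a)] For small $U$, two points of $X_j$ in the same coset of $U$ lie in the same coset $A_jk$.
\item[(b)] The sets $X_j\cap X_k$, $j\ne k$, are finite, and there are arbitrarily small open normal subgroups $U$ such that $UX_j\cap UX_k=U(X_j\cap X_k)$ for all $j\ne k$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $X_j$ is a finite union of closed cosets. The finiteness in (b) holds because $A_j\cap A_k=1$, by (P2).

Both observations apply also to the closures of axes in the Cayley graph. So we can choose a small $U_0$ such that the non-trivial $A_j$ define distinct simple loops in the corresponding finite cover. Of two distinct simple loops, each has an edge that is not in the other. Hence the generators of any two non-trivial groups $A_j\cap U_0$ and $A_k\cap U_0$ are part of a basis of $H_1(U_0;\wh\Z)$.

Consider the pairs $(ar,br)$ with $r\in X_j\cap X_k$, $a\in A_j\cap U_0$ and $b\in A_k\cap U_0$. They form an open subset of $X_j\times X_k$ that contains all pairs with equal coordinates. By compactness, for small $U_1\le U_0$ every pair $(p,q)\in X_j\times X_k$ with $pq^{-1}\in U_1$ has this form.

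Let $m$ be the exponent of $U_0/U_1$, and let $U$ be the intersection of $U_1$ with the kernel of $U_0\to H_1(U_0;\Z/m)$. If $pq^{-1}=ab^{-1}\in U$, then $a$ is an $m$-th power in $A_j\cap U_0$. Hence $a\in U$ and $p\in Ur$.
\end{proof}

Let $\cB_L$ be the subforest of $\cB(F)$ spanned by the frames and by $\wh L$.

\begin{prop}\label{prop:loc_rigid}
Let $L$ be rigid.
\begin{itemize}
\item[(a)] For small $U$, no member of $L$ lies in the span in $\cM$ of a $(U\cap F)$-orbit of lines that does not contain it.
\item[(b)] Every minimal null set lies in one component of $\cB_L$.
\end{itemize}
\end{prop}

\begin{proof}
Let $T$ be a Cayley tree of $F$. For $0\ne d\in\cM$ put $\Car(d)=\{g\in F\mid d\in\cM_g\}$, and give $g\in\Car(d)$ the \textit{label} $g^{-1}d\in\cM_1$. There are finitely many labels, so $\Car(d)$ is a finite union of cosets of the stabilizer of $d$. Distinct lines have distinct non-zero images in $\cM$. By Lemma \ref{lem:fixed}, $\Car(d)$ is therefore finite unless $d$ is a line $\ell\in L$, in which case it is a finite union of cosets of $\ell$.

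(a) By Lemma \ref{lem:exact}(a), for small $U$ the sets $\Car(\ell)$, with $\ell$ in one orbit, are pairwise disjoint. Let $W_g$ be spanned by the member of the orbit that lies in $\cM_g$, if there is one, and let $W_g=0$ otherwise. Put $\zeta_g=0$. Lemma \ref{lem:ext} gives a cycle that vanishes on the orbit but not on a given line outside it.

(b) For $x\in\wh F$, the set $x\ol{\Car(d)}$ inherits labels. If $d=\ell$ is a line, this labelled set depends only on $x\ol\ell x^{-1}$, and it meets only the frames adjacent to this profinite line. All these labelled sets have the following property.
\begin{itemize}
\item[$(*)$] If $p$ has label $a$, and $s$ is a generator or an inverse generator with $s^{-1}a\in\cM_1$, then $ps$ lies in the same set and has label $s^{-1}a$.
\end{itemize}

Let $A$ be null, and let $A_1$ be its intersection with a component of $\cB_L$. We show that $A_1$ is null. Suppose instead that $z_0(A_1)=1$ for a cycle $z_0$.

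Choose a finite subforest $\Phi\subseteq\cB_L$ that contains $A$, has no isolated vertices, and has connected or empty intersection with each component. For each frame $xF\in\Phi$, let $N_x\le\cM$ be the span of the lines $x^{-1}\ell x$, where $\ell\in\Phi$ is adjacent to $xF$. Let $X_1,\dots,X_n$ be the distinct labelled sets $x\ol{\Car(d)}$ with $0\ne d\in N_x$. Colour them black if they come from the component of $A_1$, and white otherwise.

We claim that for every $p\in\wh F$ the labels at $p$, together with $0$, form a subspace and come from sets of one colour. Since $\cB_L$ is a forest, a line adjacent to two frames of $\Phi$ lies in $\Phi$. So if $p=xg$ lies in a frame $xF\in\Phi$, the labels at $p$ are the non-zero elements of $g^{-1}(N_x\cap\cM_g)$. A frame outside $\Phi$ is adjacent to at most one of the lines that give the $X_j$, so its points carry at most one label. This proves the claim.

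Choose $U$ satisfying both parts of Lemma \ref{lem:exact}. Take it so small that $z_0$ is $U$-invariant, and that the finitely many points of the sets $X_j\cap X_k$ lie in distinct cosets of $U$. Then all labels that occur in a coset $Ug$ occur at a single point of it, and they come from sets of one colour.

For $g\in F$, let $g^{-1}W_g$ consist of these labels and $0$. Let $\zeta_g$ be the restriction of $z_0$ if the colour is black, and zero otherwise. By $(*)$, Lemma \ref{lem:ext} applies. By continuity, the resulting cycle equals $z_0$ on $A_1$ and vanishes on $A-A_1$. This contradicts the nullity of $A$.
\end{proof}

We now use the relative JSJ decomposition of Cashen \cite[Relative JSJ-Decomposition Theorem]{Cas}. For a connected pattern $L$, it gives a line tree $\cT$ on which every automorphism of $F$ preserving $L$ acts, and which has the following properties.
\begin{itemize}
\item[(J1)] The members of $L$ are line vertices, and $\cT$ is their convex hull.
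\item[(J2)] For each big vertex $v$, the stabilizers of the edges at $v$ are distinct lines of $F_v$. They form a pattern $L_v$ that is rigid or a surface pattern.
\item[(J3)] A line vertex outside $L$ has valence at least $2$. If its valence is $2$, it has a rigid neighbour.
\end{itemize}
To obtain this form of the statement, attach a leaf to Cashen's tree for each member of $L$ that is not already a vertex. Then glue surface vertices across any line vertices that violate (J3).

For a big vertex $v$ we identify $L_v$ with the set of adjacent line vertices. The Mayer--Vietoris sequence of $\cT$ with coefficients in $\Ft[F]$, together with the identification of $H^1(F;\Ft[F])$ with the locally constant functions on $\partial F$ modulo constants, gives the following.
\begin{itemize}
\item[(J4)] A finite set of line vertices is a cut of the pattern of all line vertices if and only if it meets each $L_v$ in a cut of $L_v$.
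\end{itemize}

\begin{prop}\label{prop:loc_JSJ}
If $L$ is connected, then every minimal null set lies in one abstract component of $\wh\cT$.
\end{prop}

\begin{proof}
Let $A$ be null, let $A_1$ be its part in one abstract component, and suppose that $z_0(A_1)=1$ for a cycle $z_0$. Let $\Phi$ be the finite forest formed by the convex hulls of the parts of $A$ in the various abstract components. By compactness, a small subgroup $U$ has the following properties.
\begin{itemize}
\item The cycle $z_0$ is $U$-invariant.
\item The map $\cT\to Y:=U\bs\wh\cT$ is injective on the edges at each line vertex.
\item The subgroup $U\cap F_v$ satisfies Proposition \ref{prop:loc_rigid}(a) for every rigid vertex $v$.
\item The forest $\Phi$ embeds in $Y$, and its components have images at distance greater than $8$ from each other.
\end{itemize}
Replace $U$ by the preimage of a finite cover of $Y$ of large girth. This does not change the vertex stabilizers, so the four properties persist. Let $X\subseteq Y$ be the image of $\Phi$. Now every reduced path of length at most $8$ with both ends in $X$ lies in $X$.

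Call a vertex \textit{soft} if it is a surface vertex, or a line vertex of valence two outside $L$. Let $Z$ be the union of $X$ and all reduced paths that start in $X$ and whose interior vertices are soft and outside $X$. By (J3), these paths have length at most $4$. So each component of $Z$ contains exactly one component of $X$. If a vertex of $Z$ is incident to an edge outside $Z$, then it is not in $X$, it is not soft, and it is incident to exactly one edge of $Z$.

Let $B$ be the set of members of $L$ whose image in $Y$ lies in the image of $A$. Consider a cut $S=\delta f\subseteq B$. Let $S^+$ be the finite set of all line vertices whose endpoints are separated by $f$, so that $S^+\cap L=S$. Let $\Psi$ be the finite forest formed by all edges at the vertices of $S^+$. By (J4), no big vertex is a leaf of $\Psi$. So all leaves of $\Psi$ lie in $S$, and hence over $X$.

We claim that $\Psi$ lies over $Z$. Otherwise, take a leaf $y$ of the forest formed by those edges of $\Psi$ that do not lie over $Z$. Then $y$ does not lie over $X$, so it is not a leaf of $\Psi$. Its remaining edges in $\Psi$ lie over a single edge of $Z$, and $y$ is not soft. If $y$ is rigid, the cut $S^+\cap L_y$ contradicts Proposition \ref{prop:loc_rigid}(a). If $y$ is a line vertex, it is not in $L$, so it has valence at least $3$. This contradicts the injectivity on the edges at $y$, and proves the claim.

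By (J4), the part of $S$ in each component of $\Psi$ is a cut. By the claim, each such part lies over one component of $X$. Hence the function on $B$ that equals $z_0$ over $A_1$ and $0$ elsewhere vanishes on $S$. It therefore defines a $(U\cap F)$-invariant linear form on the span $W\le\cM$ of $B$. Lemma \ref{lem:ext}, with $W_v=W\cap\cM_v$, extends this form to a cycle $z$. Then $z(A)=z_0(A_1)=1$, a contradiction.
\end{proof}

\section{Plain groups}\label{sec:plain}
In this section $V,V'$ are plain groups with patterns $L,L'$, and $\alpha:\wh V\to\wh{V'}$ is an isomorphism with $\alpha(\wh L)=\wh{L'}$. We assume that $L'$ is connected, and then so is $L$. Fix torsion-free normal subgroups $F,F'$ of finite index with $\alpha(\ol F)=\ol{F'}$. If $V'$ is non-elementary, the JSJ tree $\cT'$ of $(F',L')$ is a line tree for $V'$.

\begin{prop}\label{prop:transfer}
If $V'$ is non-elementary, then $V$ has a line tree $\cT$ such that the members of $L$ are line vertices and $\alpha$ matches $\cT$ and $\cT'$.
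\end{prop}

\begin{proof}
Identify $\wh V$ with $\wh{V'}$ by means of $\alpha$. By Lemma \ref{lem:classes}, any two members of $L$ are joined by a chain of minimal null sets. By Proposition \ref{prop:loc_JSJ}, $L$ lies in one abstract component of $\wh{\cT'}$. Let $\cT$ be its convex hull there, which is a $V$-tree.

Every edge of $\cT$ separates two members of $L$, so by Lemma \ref{lem:conn} its stabilizer in $F$ is non-trivial. By (P2), each line vertex of $\cT$ is the closure of a line of $V$, and two such vertices in the same $\wh V$-orbit lie in the same $V$-orbit. Edge stabilizers in $\wh V$ are open in the stabilizers of line vertices. Hence two edges of $\cT$ in the same $\wh V$-orbit lie in the same $V$-orbit, and the stabilizer in $\wh V$ of an edge of $\cT$ is the closure of its stabilizer in $V$.

Thus $V\bs\cT$ is finite, the vertex stabilizers in $V$ are finitely generated, and the natural map $\wh\cT\to\wh{\cT'}$ is injective on edges. Its image is closed and connected and contains $L'$. By (T2) and (J1), it is surjective. Applying (T1) to both trees shows that it is also bijective on vertices.
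\end{proof}

\begin{prop}\label{prop:rigid}
If $V,V'$ are free and $L'$ is rigid, then $V$ is an anchor of $\alpha$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:transfer} to $\alpha^{-1}$ and the JSJ tree of $(V,L)$. Since $L'$ is rigid, $V'$ fixes a vertex of the resulting tree. Hence $V$ fixes a vertex of its JSJ tree, so $L$ is rigid or a surface pattern. The second case is excluded by Lemma \ref{lem:classes}.

By Lemma \ref{lem:classes} and Proposition \ref{prop:loc_rigid}(b), $\alpha(L)$ lies in one component of $\cB_{L'}$. The group $V$ acts on this tree with trivial or cyclic edge stabilizers, and the members of $L$ are elliptic. As $L$ is rigid, $V$ fixes a vertex. This vertex is a frame, because $V$ is non-abelian.
\end{proof}

\begin{thm}\label{thm:plain}
Suppose that the members of $L$ are anchors. Then there is an isomorphism $\varphi:V\to V'$ that agrees with $\alpha$ on the following subgroups:
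\begin{itemize}
\item every finite subgroup;
\item every anchor that has a finite generating set whose elements and pairwise products each have finite order or lie in a member of $L$.
\end{itemize}
\end{thm}

\begin{proof}
The elementary case is Lemma \ref{lem:basic}(c). Otherwise take $\cT$ from Proposition \ref{prop:transfer}. For each big vertex $v$, the edge groups form a pattern in $F_v$ that corresponds under $\alpha_v$ to $L'_{v'}$.

If $v'$ is rigid, then $V_v$ is an anchor of $\alpha_v$, by Proposition \ref{prop:rigid} and Lemma \ref{lem:basic}(d). After normalization, $\alpha_v(V_v)$ is a finitely generated subgroup of $V'_{v'}$ that is dense in the completion, so it equals $V'_{v'}$. Let $\varphi_v$ be this isomorphism.

If $v'$ is a surface vertex, then so is $v$, by Lemma \ref{lem:classes}. Non-elementary plain groups have no non-trivial finite normal subgroups. By Nielsen realization \cite{Ker}, $V_v$ and $V'_{v'}$ are therefore orbifold groups as in Section \ref{sec:surf}, and their boundary lines are the edge groups.

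For each line vertex $c$, the map $\alpha$ sends a primitive translation to a conjugate of the $\lambda_c$-th power of a primitive translation. The unit $\lambda_c$ is defined up to sign. It is $\pm1$ if $c\in L$ or if $c$ has a rigid neighbour. By Lemma \ref{lem:orient}, it is the same for all neighbours of a surface vertex. As $\cT$ is connected, $\lambda_c=\pm1$ for all $c$.

So all line vertices are anchors, and for a surface vertex $v$ the boundary lines are anchors of $\alpha_v$. Choose $\varphi_v$ by Proposition \ref{prop:surf}, and then $\varphi$ by Lemma \ref{lem:assembly}. Each subgroup in the statement is a finitely generated anchor, and it fixes a vertex of $\cT$ by Serre's lemma. By Lemma \ref{lem:elliptic}, $\varphi$ agrees with $\alpha$ on it.
\end{proof}

\section{Free products}\label{sec:free_prod}
In this section we prove Theorem \ref{thm:free_prod}. Write $G=G_1*\dots*G_k*F_r$, where the factors $G_i$ are non-trivial, freely indecomposable, automorphism separable and not isomorphic to $\Z$. Let $\alpha$, $\iota_j$ and $\iota_j'$ be as in Definition \ref{df:AS}. We may assume that each $\iota_j$ is the inclusion of a non-trivial subgroup $H_j$, and we write $w'=\iota'_j(w)$ for $w\in H_j$.

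The automorphisms of $G$ that preserve the conjugacy class of each $G_i$ form a subgroup of finite index. After composing $\alpha$ with an automorphism of $G$, we may thus assume that its restriction to each $\wh{G_i}$ is conjugate to some $\alpha_i\in\cAut(G_i)$.

For a tuple $N=(N_i)$ of characteristic finite index subgroups $N_i\le G_i$, let
$$\pi_N:G\to G_N:=(G_1/N_1)*\dots*(G_k/N_k)*F_r$$
be the natural map. Then $\alpha$ induces an automorphism $\alpha_N$ of $\wh{G_N}$. We call $N$ \textit{deep} if all the $N_i$ are sufficiently small.

Choose a finite generating set for each $H_j$, and let $\mathcal W_j$ consist of the generators and their pairwise products. An element of $G$ is hyperbolic if and only if it has infinite order in $G_N$ for deep $N$. So $w\in\mathcal W_j$ is hyperbolic if and only if $w'$ is. Let $L$ be the pattern generated by the axes of the hyperbolic elements of $\bigcup\mathcal W_j$, and let $L'$ be the pattern generated by the axes of their images. Fix taut trees $T,T'$ for them, with associated trees $\Theta,\Theta'$.

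By Serre's lemma, each $H_j$ is conjugate into a factor or else stabilizes a class of $L$. In the second case the class is the one containing the axes of the hyperbolic elements of $\mathcal W_j$. The same holds for $\iota'_j(H_j)$.

For a class $C$, the action on $T_C$ gives a decomposition
$$K=K_C=\Big(\mathop{\ast}_{e}B_e\Big)*F_s,$$
where the $B_e$ are finitely many non-trivial finitely generated vertex stabilizers. We identify $B_e$, by conjugation, with a subgroup of some $G_{i(e)}$. We use primes for the corresponding objects associated with $L'$.

\begin{prop}\label{prop:K}
There is a bijection $C\mapsto C'$ between representatives of the orbits of classes of $L$ and of $L'$, together with isomorphisms $\varphi_C:K_C\to K_{C'}$, such that the following hold.
\begin{itemize}
\item[(a)] The map $\varphi_C$ sends each $B_e$ onto a conjugate of some $B'_{\tau(e)}$, where $\tau$ is a bijection and $i(\tau(e))=i(e)$. The induced map $B_e\to B'_{\tau(e)}$ is conjugate in $\wh{G_{i(e)}}$ to the restriction of $\alpha_{i(e)}$.
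\item[(b)] If $H_j\le K_C$ is not conjugate into a factor, then the restriction of $\varphi_C$ to $H_j$ is conjugate in $G$ to $\iota'_j$.
\end{itemize}
\end{prop}

\begin{proof}
\underline{\textit{Step 1:}} \textit{finite factors.}

For deep $N$, the quotient $T_N$ of $T$ by $\ker\pi_N$ is a Grushko tree for $G_N$. Axes in $L$ map to axes, and distinct axes through an edge stay distinct. The Whitehead graphs of $T$ cover those of $T_N$, with arbitrarily large injectivity radius. By Lemma \ref{lem:taut}(a), a smallest defect in $T_N$ has size bounded independently of $N$, so it would lift to $T$. Hence $T_N$ is taut. Its orbits of classes correspond to those of $T$, and the stabilizer of the image of $C$ is
$$K_N=\pi_N(K)=\Big(\mathop{\ast}_e\pi_N(B_e)\Big)*F_s.$$

By Lemma \ref{lem:classes}, $\alpha_N$ gives a bijection between the orbits of classes. After normalization it restricts to an isomorphism $\wh{K_N}\to\wh{K'_N}$. Fix an ultrafilter on the set of all $N$ that contains every set of the form $\{N\mid N_i\le N^0_i \text{ for all } i\}$. All data that take finitely many values, such as this bijection, are constant for almost all $N$.

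Conjugate the $H_j$ and $\iota'_j$ so that, whenever $H_j$ is not conjugate into a factor, it lies in one of the chosen groups $K$ and $\iota'_j(H_j)$ lies in the corresponding $K'$. An element of $\wh{G_N}$ that conjugates $\alpha_N|_{H_j}$ to $\pi_N\iota'_j$ takes a line in the closure of the class to another such line. It therefore lies in $\wh{K'_N}$.

Theorem \ref{thm:plain} and Lemma \ref{lem:basic}(b) now give an isomorphism $\varphi_N:K_N\to K_N'$. On the image of each such $H_j\le K$, it is conjugate in $K'_N$ to the map induced by $\iota'_j$. It also agrees with $\alpha_N$ on finite subgroups. Up to conjugation in $K'_N$, it restricts to isomorphisms $\beta_{e,N}:\pi_N(B_e)\to\pi_N(B'_{\tau(e)})$. The retractions of $G_N$ onto its factors show that $i(\tau(e))=i(e)$, and that $\beta_{e,N}$ is induced by $\alpha_{i(e)}$ and a conjugation in that factor. The ultralimit is an isomorphism $\beta_e:\ol{B_e}\to\ol{B'_{\tau(e)}}$ that is conjugate to $\alpha_{i(e)}$ in $\wh{G_{i(e)}}$.

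\smallskip\noindent
\underline{\textit{Step 2:}} \textit{passing to the limit.}

Let $K^\sharp=(\ast_e\ol{B_e})*F_s$ be the abstract free product, and define $K'^\sharp$ similarly. We construct a homomorphism $\varphi:K^\sharp\to K'^\sharp$ with three properties:
\begin{itemize}
\item it is conjugate to $\beta_e$ on $\ol{B_e}$;
\item it is conjugate to $\iota'_j$ on each $H_j\le K$ as above;
\item it induces an isomorphism of the free quotients $F_s$.
\end{itemize}
The method is the usual reduction of equations in a free product to equations in the factors (cf. \cite{DL}).

The first two requirements form a finite system of equations. The unknowns are the images of a basis of $F_s$ and the conjugators. The constants are the letters of the words $w'$ and the images under the $\beta_e$ of the syllables of the words $w$, for $w\in\mathcal W_j$. Adding unknowns, we may assume that each equation has the form $XYZ=1$, with inverses allowed, or the form $X=c$ with $c$ a constant letter. For almost all $N$, the map $\varphi_N$ solves the corresponding system in $K_N'$.

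Write this solution in reduced words, whose letters are basis elements, their inverses and non-trivial elements of the factors. For each equation $XYZ=1$ there are letter-by-letter equalities
$$X=AxB^{-1},\qquad Y=ByD^{-1},\qquad Z=DzA^{-1},$$
where $x,y,z$ lie in one factor, $xyz=1$, and trivial letters are omitted. Call these elements $x,y,z$, and the constants that lie in factors, \textit{active}. They form a list of fixed length, and each has an ultralimit in a factor of $K'^\sharp$.

For almost all $N$, the active elements lie in the same factors, the same ones are trivial, and the same equalities hold among them and their inverses. Fix one such $N$. In the solution for this $N$, replace each active letter or its inverse by the corresponding ultralimit or its inverse. Replace all other letters from the factors by $1$, and keep the basis letters. This substitution is well defined and commutes with inversion. It preserves the displayed equalities and the relations $xyz=1$. So we obtain a solution in $K'^\sharp$, and it induces the same map on $F_s$ as $\varphi_N$. This gives $\varphi$. In the same way, the maps $\varphi_N^{-1}$ give $\psi:K'^\sharp\to K^\sharp$.

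\smallskip\noindent
\underline{\textit{Step 3:}} \textit{$\varphi$ is an isomorphism.}

By Kurosh's theorem, the image of $\varphi$ is the free product of one conjugate of each $\ol{B'_{\tau(e)}}$ and a group $M$. The group $M$ is generated by $s$ elements and maps onto $F_s$, so it maps isomorphically onto $F_s$. Hence the image can be identified with $K^\sharp$ in such a way that $\varphi$ becomes a surjective endomorphism that is a conjugation on each factor. It induces surjective endomorphisms of the Hopfian groups $K_N$, so it is injective. The same holds for $\psi$.

Put $\theta=\psi\varphi$. It is a conjugation on each factor and on each $H_j$. We show that it is onto by a stable image argument, as in \cite{IT}. By Lemma \ref{lem:conn}, $K$ has no free splitting relative to the $B_e$ and $C$. Since the $B_e$ are non-trivial, $K^\sharp$ has no free splitting relative to its factors and $C$.

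Fix a Grushko tree for $K^\sharp$, and let $T_n$ be the minimal subtree of $M_n=\theta^n(K^\sharp)$. By the Kurosh decomposition above, $T_n$ is a Grushko tree for $M_n$, and its non-trivial vertex stabilizers are full stabilizers in $K^\sharp$. Every edge of the graph $\Gamma_n=M_n\bs T_n$ is crossed by the loop of $\theta^n(w)$ for some hyperbolic $w$ in one of the sets $\mathcal W_j\subseteq K$. The lengths of these loops do not depend on $n$, so the number of edges of $\Gamma_n$ is bounded.

The elements $\theta^{n+1}(w)$ and $\theta^n(w)$ are conjugate in $M_n$, so the map $\Gamma_{n+1}\to\Gamma_n$ is onto. For large $n$ it is bijective on edges. It is then bijective on vertices, since both graphs have first Betti number $s$. It is also an isomorphism on vertex groups. Thus $M_{n+1}=M_n$. As $\theta$ is injective, it is onto, and so $\varphi$ is an isomorphism.

\smallskip\noindent
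\underline{\textit{Step 4:}} \textit{back to $K$.}

Enlarging the vertex groups of $K\bs T_C$ gives a Grushko tree for $K^\sharp$. It is the union of the translates of $T_C$, and these have no edges in common. So this tree is taut for the pattern $K^\sharp C$, the classes are the translates of $C$, and the stabilizer of $C$ is $K$.

The isomorphism $\varphi$ preserves the factors and the patterns, so it preserves cuts and classes. After a conjugation, $\varphi(C)=C'$ and $\varphi(K)=K'$. Let $\varphi_C$ be the restriction. The element conjugating $\varphi|_{H_j}$ to $\iota'_j$ takes an axis in $C'$ to an axis in $C'$, so it lies in $K'$. This proves (b).

The non-trivial subgroup $\varphi(B_e)\le K'$ fixes a unique vertex, which lies in $T'_{C'}$. So the element conjugating $\beta_e$ to $\varphi|_{\ol{B_e}}$ lies in $K'\,\ol{B'_{\tau(e)}}$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free_prod}]
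Suppose that $H_j$ is conjugate into a factor, say $H_j\le G_i$. Then $\iota'_j(H_j)$ is also conjugate into a factor. The retraction onto $\wh{G_i}$ shows that this factor is $G_i$. After conjugating $\iota_j'$ into $G_i$, it also shows that $\iota'_j$ is conjugate in $\wh{G_i}$ to $\alpha_i|_{H_j}$.

Since $G_i$ is automorphism separable, there is $\varphi_i\in\Aut(G_i)$ that is conjugate in $G_i$ to $\iota_j'$ on each of these $H_j$, and to the map from Proposition \ref{prop:K}(a) on each $B_e$ with $i(e)=i$.

Remove the trivial edge groups and trivial vertex groups from the graph of groups $G\bs\Theta$. What remains is a possibly disconnected graph of groups $\Delta$, with vertex groups $K_C$ and $G_i$ and edge groups $B_e$. The group $G$ is the free product of the fundamental groups of the components of $\Delta$ and a free group. The same holds for $\Theta'$ and $\Delta'$.

The maps $\varphi_C$ and $\varphi_i$ give an isomorphism $\Delta\to\Delta'$. Comparing first Betti numbers shows that the two free groups have equal rank. We obtain $\varphi\in\Aut(G)$ that is conjugate to $\varphi_C$ on each $K_C$ and to $\varphi_i$ on each $G_i$. It is therefore conjugate to $\iota'_j$ on every $H_j$.
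\end{proof}

\section{Proof of the main result}\label{sec:main}
Let $G$ be torsion-free, hyperbolic and virtually compact special. Its non-cyclic Grushko factors are one-ended and quasiconvex, hence virtually compact special \cite{HW}. The group $\Z$ is clearly automorphism separable. By Theorem \ref{thm:free_prod}, we may assume that $G$ is one-ended.

We use the following theorem of Bogopolski and Ventura \cite{BV}. For every tuple $(a_1,\dots,a_n)$ in a torsion-free hyperbolic group there is a constant $R$ with this property: if $W(b_1,\dots,b_n)$ is conjugate to $W(a_1,\dots,a_n)$ for all words $W$ of length at most $R$, then the two tuples are simultaneously conjugate. Since $G$ is conjugacy separable \cite{Min12}, Theorem \ref{thm:main} reduces to the next statement.

\begin{prop}
Let $G$ be one-ended, and let $\alpha\in\cAut(G)$. There is $\varphi\in\Aut(G)$ that agrees with $\alpha$ on every cyclic anchor.
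\end{prop}

\begin{proof}
Closed surface groups are covered by Proposition \ref{prop:surf}. Otherwise we use the canonical JSJ tree $\cT$ of $G$ \cite{Bow,GL,Lev}. It is a line tree, possibly a single vertex, on which $\Aut(G)$ acts. Each big vertex is either \textit{rigid} or a surface vertex whose boundary subgroups are the incident edge groups. A finite index subgroup of $\Aut(G)$ acts trivially on $G\bs\cT$, and acts by conjugations on the line vertex groups and the rigid vertex groups.

We may assume that $\alpha$ lies in the closure of this subgroup. By compactness, $\alpha$ matches $\cT$ with itself, acts trivially on the quotient graph, and is a conjugation on every line vertex group and every rigid vertex group.

\smallskip\noindent
\underline{\textit{Step 1:}} \textit{surface vertices.}

For one surface vertex $v$ in each orbit, apply Proposition \ref{prop:surf} to $\alpha_v$. The resulting automorphism $\varphi_v$ is a conjugation on each boundary subgroup, by Lemma \ref{lem:basic}(b). So these automorphisms extend to an automorphism of $G$ that acts by conjugations on the other vertex groups.

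Compose $\alpha$ with the inverse of this automorphism. Now, for every big vertex $v$, the map $\alpha$ is a conjugation on each anchor of $\alpha_v$. By Lemma \ref{lem:elliptic}, it is a conjugation on every elliptic cyclic anchor.

\smallskip\noindent
\underline{\textit{Step 2:}} \textit{twisting parameters.}

Let $e$ be an edge joining a line vertex $c$ to a big vertex $v$. Call $e$ \textit{tied} if $G_e$ lies in a non-cyclic anchor $M\le G_v$ of $\alpha_v$. In that case $\alpha$ acts on $M$ as conjugation by an element $y_e\in\wh G$, which is unique by (P2). This element does not depend on $M$. That is clear if $v$ is rigid, and otherwise it follows from the last assertion of Proposition \ref{prop:surf}. Thus $y_{ge}=\alpha(g)y_eg^{-1}$ for all $g\in G$.

For each line vertex $c$, choose $y_c$ that induces $\alpha$ on $G_c$, subject to $y_{gc}=\alpha(g)y_cg^{-1}$. For a tied edge $e$ at $c$, the element $z_e=y_c^{-1}y_e$ centralizes $G_e$, so it lies in $\ol{G_c}$. Moreover, $z_{ge}=gz_eg^{-1}$.

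Choose representatives for the cosets of $G_c$ in $\ol{G_c}$, equivariantly in $c$. Write $z_e$ as the product of a representative and an element $n_e\in G_c$. Put $n_e=1$ if $e$ is not tied. Then $n_{ge}=gn_eg^{-1}$, and for tied edges $e,e'$ at $c$ we have
\begin{equation}\label{eq:twist}
y_e^{-1}y_{e'}\in G\quad\Longrightarrow\quad y_e^{-1}y_{e'}=n_e^{-1}n_{e'}.
\end{equation}

Define elements $w_u\in G$, for the vertices $u$ of $\cT$, by setting $w_u=1$ at a base vertex and $w_v=w_cn_e$ for each edge $e=(c,v)$. The element $\tau(g)=w_{gu}\,g\,w_u^{-1}$ does not depend on $u$. The map $\tau$ is the product of the Dehn twists by the $n_e$ along the edges of $G\bs\cT$, up to an inner automorphism. So it is an automorphism of $G$, and it is a conjugation on every vertex group. In particular, $\tau$ agrees with $\alpha$ on elliptic cyclic anchors.

\smallskip\noindent
\underline{\textit{Step 3:}} \textit{hyperbolic elements.}

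Let $\langle h\rangle$ be an anchor with $h$ hyperbolic. Normalize $\alpha$ so that $h'=\alpha(h)\in G$; this multiplies all $y_e$ and $y_c$ on the left by one element. By (T3), $\alpha$ maps the closure of the axis of $h$ onto the closure of the axis of $h'$. The abstract components of the latter closure are the translates of the axis by $\ol{\langle h'\rangle}$. Normalizing by an element of this group, we may assume that $\alpha$ maps the axis of $h$ into $\cT$.

Let $c$ be a line vertex on the axis. Then $\alpha(c)=y_cc$ lies in $\cT$, so $y_c\in G\,\ol{G_c}$ and $\alpha(G_c)\le G$. If $e,e'$ are the two edges of the axis at a big vertex $v$, it follows that $\alpha$ maps the non-cyclic group $\langle G_e,G_{e'}\rangle$ into $G_{\alpha(v)}$. Hence $e$ and $e'$ are tied and $y_e=y_{e'}$. By Lemma \ref{lem:basic}(a), this element lies in $G$.

Let $v(e)$ denote the big end of $e$. By \eqref{eq:twist}, the element $y=y_ew_{v(e)}^{-1}$ is also the same for the two edges of the axis at a line vertex. So it is constant along the axis. For any edge $e$ of the axis we obtain
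$$\alpha(h)=y_{he}\,h\,y_e^{-1}=y\,w_{hv(e)}\,h\,w_{v(e)}^{-1}\,y^{-1}=y\,\tau(h)\,y^{-1}.$$
Thus $\tau$ agrees with $\alpha$ on $\langle h\rangle$. This proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Applications to right angled Artin groups}\label{sec:RAAG}
To handle centres we need an approximation lemma.

\begin{lemma}\label{lem:linear}
Let $f:\Z^n\oplus\Z^s\to\wh\Z^n$ be a homomorphism whose restriction to $\Z^n$ has a matrix $M$ of determinant $\pm1$. Then there is a homomorphism $\Z^n\oplus\Z^s\to\Z^n$ that is invertible on $\Z^n$ and coincides with $f$ on $\Lambda=f^{-1}(\Z^n)$.
\end{lemma}

\begin{proof}
Since $\wh\Z/\Z$ is torsion-free, $\Lambda$ is a direct summand. So $f|_\Lambda$ has an integral extension, and any two extensions differ by a map that factors through $\Z^{n+s}/\Lambda$. Put the map $\Z^n\to\Z^{n+s}/\Lambda$ in Smith normal form, with diagonal entries $d_1,\dots,d_n$, where $d_i=0$ exactly for $i\le k$. An integer matrix is then the restriction to $\Z^n$ of an integral extension if and only if, for each $i$, its $i$-th column is congruent modulo $d_i$ to that of $M$.

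The first $k$ columns of $M$ are integral. They are independent modulo every prime, so they are part of a basis of $\Z^n$. After a change of basis in the target, $M=\left(\begin{smallmatrix}I&*\\0&M'\end{smallmatrix}\right)$ with $\det M'=\pm1$. The claim follows from the surjectivity of ${\rm SL}_{n-k}(\Z)\to{\rm SL}_{n-k}(\Z/d)$, where $d=\prod_{i>k}d_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RAAG}]
We use induction on the number of vertices. A graph with at least two vertices and no induced path on four vertices is disconnected or is a join. In the first case the group is a free product of smaller freely indecomposable groups of the same kind, and Theorem \ref{thm:free_prod} applies.

In the second case $G=\Z^n\times B$, where $B=B_1\times\dots\times B_m$ and each $B_i$ is defined by a smaller disconnected graph. The $B_i$ are centreless and directly indecomposable, so automorphisms of $B$ permute them. After composing with an automorphism of $G$, any $\alpha\in\cAut(G)$ therefore has the form
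$$(z,b)\mapsto\bigl(Mz+\chi(b),\ (\beta_1\times\dots\times\beta_m)(b)\bigr),$$
where $\det M=\pm1$, $\chi:B\to\wh\Z^n$ is a homomorphism, and $\beta_i\in\cAut(B_i)$.

Let $\iota_j,\iota'_j$ be as in Definition \ref{df:AS}. Apply the inductive hypothesis to their projections to $B_i$, to replace each $\beta_i$ by an automorphism of $B_i$. Conjugation does not change the central coordinate, so $(M,\chi)$ takes integral values on the images of the $\iota_j$. The abelianization of $B$ is free, so Lemma \ref{lem:linear} replaces $(M,\chi)$ by an integral pair, with $M$ invertible, that takes the same values there. The resulting automorphism of $G$ is the required one.
\end{proof}

\end{document}
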